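\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bbb}{\mathfrak{b}}
\newcommand{\ddd}{\mathfrak{d}}
\newcommand{\ppp}{\mathfrak{p}}
\newcommand{\continuum}{\mathfrak{c}}
\newcommand{\Meager}{\mathcal{M}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\ED}{\mathcal{ED}}
\newcommand{\SUM}{\mathcal{S}um}
\newcommand{\FF}{\mathcal{F}in\times\mathcal{F}in}
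\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\baire}{\omega^{<\omega}}
\newcommand{\Cantor}{2^{\omega}}
\newcommand{\eps}{\varepsilon}

\title[M.a.d. families below the summable ideal]{On m.a.d. families below the summable ideal\\ and antichain numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, consistently, every maximal almost disjoint family is contained in a summable ideal. In our model the ideal generated by any m.a.d. family is even Kat\v{e}tov below every tall analytic $P$-ideal. Therefore ZFC proves neither that some m.a.d. family cannot be extended to an $F_{\sigma}$-ideal (a \emph{Laflamme family}), nor that some m.a.d. family is indestructible by random forcing. We also construct a Borel ideal $\J$ whose antichain number satisfies $\cov(\Meager)\leq\aaa(\J)$, so that $\aaa<\aaa(\J)$ holds in Cohen's model.
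\end{abstract}

\maketitle

\section{Introduction}

Many properties of a maximal almost disjoint (m.a.d.) family are decided by the Borel ideals which lie above it in the Kat\v{e}tov order. Every m.a.d. family is below $\FF$, an ideal of complexity $F_{\sigma\delta\sigma}$. A basic question of the area is whether ZFC provides a m.a.d. family which is not contained in any $F_{\sigma}$-ideal. Laflamme \cite{Laflamme} constructed such a family under CH in 1992, and these families now bear his name. A companion question asks for a ZFC example of a m.a.d. family which stays maximal after adding a random real. For the background of both problems see \cite{Hrusak}, \cite{BrendleYatabe} and \cite{BGHR}.

We answer both questions in the negative. Our main result (Theorem \ref{main}) says that, relative to ZFC alone, it is consistent that
\begin{center}
\emph{every m.a.d. family is Kat\v{e}tov below every tall analytic $P$-ideal.}
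\end{center}
In this model every m.a.d. family is contained in a summable ideal and is destroyed by a random real. The proof uses a version of Laver forcing with an ultrafilter, in which the generic real may leave the tree at a set of levels of small total weight. This forcing puts a given m.a.d. family inside a summable ideal. Because of the permitted errors, the ideal also absorbs every set almost disjoint from the family, including the sets added later in the iteration.

The problem is tied to the antichain numbers $\aaa(\J)$ of the algebras $\mathcal{P}(\omega)/\J$, whose lower bounds were recently studied by Cie\'slak \cite{Cieslak}. The usual way to prove the upper bound $\aaa(\J)\leq\aaa$ is to lift a m.a.d. family to a maximal antichain of the quotient. In our model this lifting fails for the summable ideal, whichever family is used. We also show that the inequality itself is not provable for all Borel ideals: there is a Borel ideal $\J$ with $\cov(\Meager)\leq\aaa(\J)$ (Theorem \ref{borel}).\\

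Our notation for cardinal invariants follows \cite{Blass}. Ideals are proper and contain all finite sets. Dually, filters extend the Fr\'echet filter $\Fr$. For an ideal $\J$ we write $\J^{+}$ for the family of sets outside $\J$, and for a filter $F$ we write $F^{+}$ for the family of sets meeting every member of $F$. An ideal is a \emph{$P$-ideal} if any countably many of its members are almost contained in a single member. It is \emph{tall} if every infinite set has an infinite subset in the ideal. We write $\J_{0}\leq_{K}\J_{1}$ if there is a function $\pi$ with $\pi^{-1}[X]\in\J_{1}$ for all $X\in\J_{0}$. The set of positive rationals is denoted by $\mathbb{Q}^{+}$.

\subsection{Summable ideals and analytic $P$-ideals}
If $g:\omega\rightarrow[0,\infty)$ has divergent sum, then
\[
\I_{g}=\Big\{X\subseteq\omega:\sum_{n\in X}g(n)<\infty\Big\}
\]
is an $F_{\sigma}$ $P$-ideal. Ideals of this form are called \emph{summable}. In a forcing extension we always reinterpret $\I_{g}$ using the same $g$. The ideal $\SUM$ is given by $g(n)=\frac{1}{n+1}$, and $\Z$ denotes the density zero ideal. By a \emph{weight} we mean a function $f:\omega\rightarrow\mathbb{Q}^{+}$ which tends to $0$ and has divergent sum.

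\begin{theorem}(Solecki, \cite{Solecki})
For every analytic $P$-ideal $\J$ there is a lower semicontinuous submeasure $\phi$, finite on singletons, such that $\J=\{X:\lim_{m}\phi(X\setminus m)=0\}$.
\end{theorem}

\begin{lemma}\label{weight}
Every tall analytic $P$-ideal $\J$ contains $\I_{f}$ for some weight $f$.
\end{lemma}
\begin{proof}
Let $\phi$ be as above. Tallness gives $\phi(\{n\})\rightarrow0$. Choose rationals $f(n)>\phi(\{n\})$ tending to $0$. Since $\phi(X\setminus m)\leq\sum_{n\in X\setminus m}f(n)$, every set on which $f$ is summable belongs to $\J$. In particular, $f$ has divergent sum.
\end{proof}

\subsection{Ideals generated by m.a.d. families}
All m.a.d. families are assumed to be infinite. By $\I(\A)$ we denote the ideal generated by $\A$ and the finite sets. If $\A$ is m.a.d., then $X\in\I(\A)^{+}$ if and only if $X\cap A$ is infinite for infinitely many $A\in\A$. We will use the following classical fact.

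\begin{theorem}(Mathias, \cite{Mathias})\label{happy}
Let $\A$ be a m.a.d. family. If all finite intersections of a countable family of sets belong to $\I(\A)^{+}$, then this family has a pseudo-intersection in $\I(\A)^{+}$.
\end{theorem}

The next two theorems are the earlier results closest to ours. They are not needed in the proofs.

\begin{theorem}(Laflamme, \cite{Laflamme}; Minami and Sakai, \cite{MinamiSakai})
Under CH, and more generally under $\ppp=\continuum$, there is a m.a.d. family which is not contained in any $F_{\sigma}$-ideal.
\end{theorem}

A m.a.d. family $\A$ is \emph{Shelah--Stepr\=ans} if for every family $\mathcal{X}$ of nonempty finite sets, some member of $\I(\A)$ either meets all elements of $\mathcal{X}$ or contains infinitely many of them. This property is considerably stronger than being Laflamme or random-indestructible (see \cite{BGHR}).

\begin{theorem}(Raghavan, \cite{Raghavan}; see also \cite{BGHR})
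It is consistent that there are no Shelah--Stepr\=ans m.a.d. families.
\end{theorem}

Our theorem strengthens Raghavan's and follows the same general plan, which goes back to Brendle and Hru\v{s}\'ak \cite{BrendleHrusak}: guess a part of the object by $\diamondsuit$, seal it by a hitting property, and preserve this property to the end of the iteration. Rank arguments of the kind used below originate with Baumgartner and Dordal \cite{BaumgartnerDordal}. The new ingredients are the forcing with errors, the multidimensional hitting property which it creates, and the ultrafilters which allow us to preserve that property.

\section{Hitting systems}

This section contains the combinatorial part of the proof. Given a stationary $S\subseteq\omega_{1}$, the phrase \emph{for almost all $\alpha\in S$} means for all $\alpha\in S$ outside a nonstationary set. For a set $\Sigma$, a relation $B\subseteq\Sigma\times\omega^{r}$ and $X\subseteq\omega$ we put
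\[
B[X]=\{x\in\Sigma:\exists u\in X^{r}\ (x,u)\in B\}.
\]
The same notation is used when $r\in\omega$ is replaced by any finite set of indices.

\begin{definition}
A \emph{system} is a pair $(\I,\langle Y_{\alpha}:\alpha\in S\rangle)$, where $\I$ is a summable ideal, $S\subseteq\omega_{1}$ is stationary and $Y_{\alpha}\subseteq\omega$. Below, $r$ ranges over $\omega$.
\begin{itemize}
\item[--] A set $B\subseteq\omega^{r}$ is \emph{large} if it meets $(\omega\setminus Z)^{r}$ for every $Z\in\I$.
\item[--] The system is \emph{hitting} if every large $B\subseteq\omega^{r}$ meets $(Y_{\alpha})^{r}$ for almost all $\alpha\in S$.
\item[--] A filter $F$ on $\omega$ \emph{respects} the system if, whenever $B\subseteq\omega\times\omega^{r}$ satisfies $B[\omega\setminus Z]\in F^{+}$ for all $Z\in\I$, we have $B[Y_{\alpha}]\in F^{+}$ for almost all $\alpha\in S$.
\end{itemize}
\end{definition}

\begin{lemma}\label{basic}
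Let $(\I,\langle Y_{\alpha}:\alpha\in S\rangle)$ be a hitting system. Then:
\begin{itemize}
\item[(a)] if $X\in\I^{+}$, then $X\cap Y_{\alpha}$ is infinite for almost all $\alpha\in S$,
\item[(b)] the filter $\Fr$ respects the system.
\end{itemize}
\end{lemma}
\begin{proof}
In (a), each of the countably many sets $X\setminus m$ is large. For (b), suppose that $B[\omega\setminus Z]$ is infinite for all $Z\in\I$. Then for every $m$ the set $\{u:\exists n\geq m\ (n,u)\in B\}$ is large. If $(Y_{\alpha})^{r}$ meets all these sets, then $B[Y_{\alpha}]$ is infinite.
\end{proof}

We need to pass from single filters to their transfinite iterations. It is convenient to do this in topological language.

\begin{definition}
Let $\Sigma$ be a countable set. A \emph{move} from $x\in\Sigma$ is a triple $(x,\langle y_{n}:n\in\omega\rangle,F)$, where $y_{n}\in\Sigma$ and $F$ is a filter on $\omega$. A countable set of moves defines a topology on $\Sigma$: a set $G$ is open if $\{n:y_{n}\in G\}\in F$ for each of the given moves with $x\in G$.
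\end{definition}

Closures in this topology are computed as follows. Put $O_{0}=O$. For $\xi>0$ let $O_{\xi}$ consist of $O_{<\xi}=\bigcup_{\eta<\xi}O_{\eta}$ together with all $x$ which have a move such that $\{n:y_{n}\in O_{<\xi}\}\in F^{+}$. The union of all the $O_{\xi}$ is closed, and it is contained in every closed superset of $O$. Hence it equals $\overline{O}$. The \emph{rank} of $x\in\overline{O}$ is the least $\xi$ with $x\in O_{\xi}$.

\begin{lemma}\label{closure}
Let $(\I,\langle Y_{\alpha}:\alpha\in S\rangle)$ be a hitting system. Suppose that the topology of $\Sigma$ is defined by countably many moves whose filters respect the system, and let $B\subseteq\Sigma\times\omega^{r}$. Then for almost all $\alpha\in S$ we have
\[
\bigcap_{Z\in\I}\overline{B[\omega\setminus Z]}\subseteq\overline{B[Y_{\alpha}]}.
\]
\end{lemma}
\begin{proof}
We use induction on $r$. The case $r=0$ is trivial, so let $r>0$. We may assume that each $x$ has the \emph{idle} move, with $y_{n}=x$ and $F=\Fr$. These moves do not change the topology, and they are permitted by Lemma \ref{basic}.

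For a nonempty $K\subseteq r$ and $u\in\omega^{K}$ let
\[
B_{u}=\{(x,v)\in\Sigma\times\omega^{r\setminus K}:(x,u\cup v)\in B\}.
\]
Say that $x$ \emph{accepts} $u$ if $x\in\overline{B_{u}[\omega\setminus Z]}$ for every $Z\in\I$. If $x$ does not accept $u$, fix a set $Z^{x,u}\in\I$ witnessing this. For a move $\pi=(x,\langle y_{n}\rangle,F)$ and a nonempty $K\subseteq r$ let
\[
D^{\pi,K}=\{(n,u)\in\omega\times\omega^{K}:y_{n}\text{ accepts }u\}.
\]
There are only countably many $u$, $\pi$ and $K$. So for almost all $\alpha\in S$ the set $Y=Y_{\alpha}$ has the following properties, by the inductive hypothesis and by the assumption on the filters:
\begin{itemize}
\item[(i)] if $x$ accepts $u$, then $x\in\overline{B_{u}[Y]}$,
\item[(ii)] if $\pi$ is a move with filter $F$ and $D^{\pi,K}[Y]\notin F^{+}$, then there is $Z^{\pi,K}\in\I$ with $D^{\pi,K}[\omega\setminus Z^{\pi,K}]\notin F^{+}$.
\end{itemize}
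Fix such a $Y$ and put $G=\Sigma\setminus\overline{B[Y]}$. We must show that every point of $G$ has a neighbourhood disjoint from $B[\omega\setminus Z]$ for some $Z\in\I$.

If $u\in Y^{K}$, then $B_{u}[Y]\subseteq B[Y]$, so by (i) no point of $G$ accepts $u$. Thus for every move $\pi$ from a point of $G$ we have $D^{\pi,K}[Y]\subseteq\{n:y_{n}\notin G\}\notin F^{+}$, and (ii) provides the sets $Z^{\pi,K}$. As $\I$ is a $P$-ideal, some $Z^{*}\in\I$ almost contains all these sets and all the sets $Z^{x,u}$. Put $W_{m}=\omega\setminus(Z^{*}\cup m)$ and
\[
C_{m}(j,k)=\overline{B_{\{(j,k)\}}[W_{m}]},\qquad E_{m}=\bigcup\{C_{m}(j,k):j<r,\ k\in W_{m}\}.
\]
Then $B[W_{m}]\subseteq E_{m}$. It is therefore enough to prove that the sets $G\setminus E_{m}$ are open and cover $G$. Observe that for $u\in\omega^{K}$ and $m'\geq m$ we have
\begin{equation}\label{split}
B_{u}[W_{m}]\subseteq B_{u}[W_{m'}]\cup\bigcup\{B_{u\cup\{(j,k)\}}[W_{m}]:j\in r\setminus K,\ k\in W_{m}\cap m'\},
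\end{equation}
and the union on the right is finite.

First we show that every $x\in E_{m}$ accepts some $u\in(W_{m})^{K}$ with $K\neq\emptyset$. Take a maximal nonempty $K$ for which there is $u\in(W_{m})^{K}$ with $x\in\overline{B_{u}[W_{m}]}$. By maximality and \eqref{split} we get $x\in\overline{B_{u}[W_{m'}]}$ for all $m'\geq m$. If $x$ did not accept $u$, then $W_{m'}$ would be disjoint from $Z^{x,u}$ for large $m'$, which is a contradiction.

Now let $\pi=(x,\langle y_{n}\rangle,F)$ be a move with $x\in G$. By the previous paragraph, $\{n:y_{n}\in E_{m'}\}\subseteq\bigcup_{K}D^{\pi,K}[W_{m'}]$. For large $m'$ the set $W_{m'}$ is disjoint from each of the finitely many sets $Z^{\pi,K}$. Hence
\begin{equation}\label{escape}
\{n:y_{n}\notin E_{m'}\}\in F\quad\text{for all sufficiently large }m'.
\end{equation}
Applying \eqref{escape} to the idle moves, we see that the sets $G\setminus E_{m}$ cover $G$.

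Finally, let $(x,\langle y_{n}\rangle,F)$ be a move with $x\in G\setminus E_{m}$, and take $m'\geq m$ as in \eqref{escape}. The set
\[
C=\bigcup\{C_{m}(j,k):j<r,\ k\in W_{m}\cap m'\}
\]
is closed and contained in $E_{m}$. Taking closures in \eqref{split} for $u=\{(j,k)\}$ with $k\in W_{m'}$ gives $C_{m}(j,k)\subseteq C_{m'}(j,k)\cup C$. So $E_{m}\subseteq E_{m'}\cup C$. The point $x$ lies in the open set $G\setminus C$, and so $\{n:y_{n}\in G\setminus C\}\in F$. Together with \eqref{escape} this yields $\{n:y_{n}\in G\setminus E_{m}\}\in F$. Thus $G\setminus E_{m}$ is open.
\end{proof}

Our next goal is to find ultrafilters which avoid a given m.a.d. family and respect given systems. The following lemma will handle the limit steps of the construction.

\begin{lemma}\label{positive}
Let $(\I,\langle Y_{\alpha}:\alpha\in S\rangle)$ be a hitting system, let $\A$ be a m.a.d. family and let $T\in\I(\A)^{+}$. Suppose that $B\subseteq\omega\times\omega^{r}$ and $T\setminus B[\omega\setminus Z]\in\I(\A)$ for all $Z\in\I$. Then $T\cap B[Y_{\alpha}]\in\I(\A)^{+}$ for almost all $\alpha\in S$.
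\end{lemma}
\begin{proof}
Choose distinct $A_{i}\in\A$, $i\in\omega$, with $T\cap A_{i}$ infinite. Let $\Sigma$ consist of $\omega$ together with new points $a_{i}$ and $\infty$. Give $a_{i}$ one move, along the increasing enumeration of $T\cap A_{i}$. Give $\infty$ one move, along $\langle a_{i}:i\in\omega\rangle$. All these moves use the filter $\Fr$. For $X\subseteq\omega$ we have $\infty\in\overline{X}$ if and only if $X\cap T\cap A_{i}$ is infinite for infinitely many $i$.

By the assumption, each $B[\omega\setminus Z]$ almost contains $T\cap A_{i}$ for all but finitely many $i$, so $\infty\in\overline{B[\omega\setminus Z]}$. By Lemmas \ref{basic} and \ref{closure}, $\infty\in\overline{B[Y_{\alpha}]}$ for almost all $\alpha\in S$. For these $\alpha$ the set $T\cap B[Y_{\alpha}]$ is $\I(\A)$-positive.
\end{proof}

\begin{proposition}\label{ultrafilter}
Assume CH. Let $\A$ be a m.a.d. family and let $(\I_{\xi},\langle Y^{\xi}_{\alpha}:\alpha\in S_{\xi}\rangle)$, for $\xi<\theta\leq\omega_{1}$, be hitting systems such that $S_{\xi}\cap S_{\zeta}$ is nonstationary for $\xi\neq\zeta$. Then there is a $\subseteq^{*}$-decreasing sequence $\langle T_{\alpha}:\alpha<\omega_{1}\rangle$ in $\I(\A)^{+}$ such that
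\[
\U=\{X\subseteq\omega:\exists\alpha\ T_{\alpha}\subseteq^{*}X\}
\]
is an ultrafilter which respects all these systems.
\end{proposition}
\begin{proof}
In this proof \emph{positive} means $\I(\A)$-positive. Replacing $S_{\xi}$ by $S_{\xi}\setminus\bigcup_{\zeta<\xi}S_{\zeta}$ removes only a nonstationary set, so we may assume that the sets $S_{\xi}$ are pairwise disjoint.

For $B\subseteq\omega\times\omega^{r}$, say that $T$ \emph{secures} $(\xi,B)$ if $T\setminus B[\omega\setminus Z]\in\I(\A)$ for all $Z\in\I_{\xi}$. This property passes to almost subsets of $T$. For two relations put
\[
B\wedge B'=\{(n,u^{\frown}u'):(n,u)\in B,\ (n,u')\in B'\}.
\]
Then $(B\wedge B')[X]=B[X]\cap B'[X]$. So a set which secures $(\xi,B)$ and $(\xi,B')$ also secures $(\xi,B\wedge B')$.

Using CH, list all subsets of $\omega$ as $X_{\alpha}$ and all pairs $(\xi,B)$ as $(\xi_{\alpha},B_{\alpha})$, for $\alpha<\omega_{1}$. (If $\theta=0$, we skip everything concerning the pairs.) We construct positive sets $T_{\alpha}$, starting with $T_{0}=\omega$.
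\begin{itemize}
\item[--] Given $T_{\alpha}$, let $T'$ be a positive one of the sets $T_{\alpha}\cap X_{\alpha}$ and $T_{\alpha}\setminus X_{\alpha}$. If $T'$ secures $(\xi_{\alpha},B_{\alpha})$, put $T_{\alpha+1}=T'$ and call $\alpha$ a \emph{$\xi_{\alpha}$-index}. Otherwise choose $Z\in\I_{\xi_{\alpha}}$ such that $T_{\alpha+1}=T'\setminus B_{\alpha}[\omega\setminus Z]$ is positive.
\item[--] Let $\alpha$ be a limit ordinal. Call $\alpha$ \emph{successful} if $\alpha\in S_{\xi}$ for some $\xi$ and all finite intersections of the family
\[
\{T_{\beta}:\beta<\alpha\}\cup\{B_{\beta}[Y^{\xi}_{\alpha}]:\beta<\alpha\text{ is a $\xi$-index}\}
\]
are positive. In this case let $T_{\alpha}$ be a positive pseudo-intersection of this family. Otherwise let $T_{\alpha}$ be a positive pseudo-intersection of $\{T_{\beta}:\beta<\alpha\}$. Both choices are possible by Theorem \ref{happy}.
\end{itemize}
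The successor steps guarantee that $\U$ is an ultrafilter.

Fix $\xi<\theta$. Let $\gamma<\omega_{1}$ and let $e\subseteq\gamma$ be a nonempty finite set of $\xi$-indices. Then $T_{\gamma}$ secures $(\xi,\bigwedge_{\beta\in e}B_{\beta})$. By Lemma \ref{positive} there is a club $C_{\gamma,e}$ such that $T_{\gamma}\cap\bigcap_{\beta\in e}B_{\beta}[Y^{\xi}_{\alpha}]$ is positive for all $\alpha\in S_{\xi}\cap C_{\gamma,e}$. Every limit $\alpha\in S_{\xi}$ in the diagonal intersection of the clubs $\bigcap_{e}C_{\gamma,e}$, $\gamma<\omega_{1}$, is successful. So almost all $\alpha\in S_{\xi}$ are successful.

Suppose now that $B[\omega\setminus Z]\in\U$ for all $Z\in\I_{\xi}$, and let $(\xi,B)=(\xi_{\beta},B_{\beta})$. Then $\beta$ is a $\xi$-index, since otherwise $T_{\beta+1}$ would be disjoint from some $B[\omega\setminus Z]$. For every successful $\alpha\in S_{\xi}$ above $\beta$ we get $T_{\alpha}\subseteq^{*}B[Y^{\xi}_{\alpha}]$, and so $B[Y^{\xi}_{\alpha}]\in\U$.
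\end{proof}

\section{M.a.d. families and Laver forcing with errors}

In this section we prove the main theorem. Fix an ultrafilter $\U$ on $\omega$ and a weight $f$. A \emph{guide} is a function $\tau:\baire\rightarrow\U$. Guides are compared and intersected pointwise. A number $j$ is a \emph{$\tau$-error} of a sequence $t$ if $t(j)\notin\tau(t|_{j})$. For $s\subseteq t$ in $\baire$ put
\[
\err_{\tau}(s,t)=\sum\{f(j):|s|\leq j<|t|\text{ and $j$ is a $\tau$-error of }t\}.
\]

\begin{definition}
The forcing $\LL(\U,f)$ consists of the triples $(s,\tau,\eps)$, where $s\in\baire$ is called the stem, $\tau$ is a guide and $\eps\in\mathbb{Q}^{+}$. We put $(t,\tau',\eps')\leq(s,\tau,\eps)$ if
\[
s\subseteq t,\qquad\tau'\subseteq\tau\qquad\text{and}\qquad\err_{\tau}(s,t)+\eps'\leq\eps.
\]
The condition $(s,\tau,\eps)$ \emph{allows} $t$ if $s\subseteq t$ and $\err_{\tau}(s,t)<\eps$.
\end{definition}

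The order is transitive, because $\err_{\tau}$ is additive along a sequence and can only grow when $\tau$ shrinks. Finitely many conditions with the same stem have a common extension, so $\LL(\U,f)$ is $\sigma$-centered. A condition allows $t$ exactly when it has an extension with stem $t$. Consequently,
\begin{equation}\label{compatible}
\text{if $p$ allows the stem of $q$, then $p$ and $q$ are compatible.}
\end{equation}
A stem can always be lengthened without errors, so the stems in the generic filter converge to a function $\ell\in\omega^{\omega}$. If $(s,\tau,\eps)$ is in the generic filter, then the sum of $f(j)$ over all $\tau$-errors $j\geq|s|$ of $\ell$ is at most $\eps$.

\begin{lemma}\label{generic}
In the extension by $\LL(\U,f)$ the following hold:
\begin{itemize}
\item[(a)] $\I^{\ell}=\{Z\subseteq\omega:\ell^{-1}[Z]\in\I_{f}\}$ is a summable ideal which contains every ground model set $X\notin\U$,
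\item[(b)] there is a real dominating the ground model.
\end{itemize}
\end{lemma}
\begin{proof}
If $X\notin\U$, then densely many conditions have a guide whose values are all disjoint from $X$. Hence $\ell^{-1}[X]\in\I_{f}$. In particular $g(k)=\sum\{f(j):\ell(j)=k\}$ is finite for each $k$. The function $g$ has divergent sum and $\I^{\ell}=\I_{g}$.

If $h$ is an increasing function from the ground model, then densely many conditions satisfy $\min\tau(t)\geq h(|t|)$ for all $t$. Hence $\{j:\ell(j)<h(j)\}\in\I_{f}$. For each $n$ let $n'$ be least with $\sum_{n\leq j<n'}f(j)\geq1$. Then the function $n\mapsto\max\{\ell(j):n\leq j<n'\}$ dominates $h$.
\end{proof}

We now connect the forcing with the topologies of the previous section. For $r\in\omega$ let $\Sigma_{r}$ be the set of triples $(t,\eps,H)$, where $t\in\baire$, $\eps\in\mathbb{Q}^{+}$, $H\subseteq|t|$ and $|H|\leq r$. From the point $(t,\eps,H)$ we have the following moves:
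\begin{itemize}
\item[--] the \emph{regular} move, with $y_{n}=(t^{\frown}n,\eps,H)$ and the filter $\U$,
\item[--] if $|H|<r$, the \emph{marking} move, with $y_{n}=(t^{\frown}n,\eps,H\cup\{|t|\})$ and the filter $\U$,
\item[--] if $\eps>f(|t|)$, one \emph{paid} move for each $k\in\omega$, with the constant sequence $y_{n}=(t^{\frown}k,\eps-f(|t|),H)$ and the filter $\Fr$.
\end{itemize}

\begin{lemma}\label{translation}
For every $r\in\omega$ the following hold.
\begin{itemize}
\item[(a)] Let $G\subseteq\Sigma_{r}$ be open and $(s,\eps,\emptyset)\in G$. Then there is a guide $\tau$ such that $(t,\eps-\err_{\tau}(s,t),H)\in G$ whenever $(s,\tau,\eps)$ allows $t$, and $H\subseteq[|s|,|t|)$ has at most $r$ elements and contains no $\tau$-error of $t$.
\item[(b)] For each $O\subseteq\Sigma_{r}$ there is a countable $\U_{O}\subseteq\U$ with the following property. If $(s,\eps,\emptyset)\in\overline{O}$, $\tau$ is a guide and $Y\subseteq\omega$ meets every member of $\U_{O}$, then there is $(t,\eps',H)\in O$ such that $s\subseteq t$, $H\subseteq[|s|,|t|)$, $t[H]\subseteq Y$ and
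\[
\err_{\tau}(s,t)<\eps+\sum_{j\in H}f(j).
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) We define $\tau(t)$ by recursion on $|t|$. For $t\supseteq s$ the number $e(t)=\eps-\err_{\tau}(s,t)$ depends only on the values of $\tau$ which are already defined. If $e(t)>0$, let $\tau(t)$ be the intersection of the sets $\{n:y_{n}\in G\}$ over all regular and marking moves from the points of $G$ of the form $(t,e(t),H)$. There are finitely many such moves, so $\tau(t)\in\U$. In all other cases put $\tau(t)=\omega$.

We check the conclusion by induction on the length of the allowed sequence. It holds for $s$. Suppose that $t\supseteq s$, that $t^{\frown}n$ is allowed and that $H$ is as in the statement for $t^{\frown}n$. By induction $(t,e(t),H\cap|t|)\in G$. If $n\in\tau(t)$, then $e(t^{\frown}n)=e(t)$, and the regular or the marking move from this point shows that $(t^{\frown}n,e(t),H)\in G$. If $n\notin\tau(t)$, then $H\subseteq|t|$ and $e(t^{\frown}n)=e(t)-f(|t|)>0$. So $(t^{\frown}n,e(t^{\frown}n),H)$ is the target of a paid move from a point of $G$, and it belongs to $G$.

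(b) For each $x\in\overline{O}\setminus O$ fix a move from $x$ such that the set $P_{x}$ of those $n$ for which $y_{n}$ has smaller rank than $x$ is positive for the filter of the move. Let $\U_{O}$ consist of the sets $P_{x}$ coming from regular and marking moves.

Start at $(s,\eps,\emptyset)$ and follow the fixed moves. At a point $x$ with first coordinate $t$, pass to $y_{n}$, where $n\in P_{x}\cap\tau(t)$ for a regular move, $n\in P_{x}\cap Y$ for a marking move, and $n\in P_{x}$ for a paid move. The rank decreases, so we reach some $(t,\eps',H)\in O$. A $\tau$-error can occur only at a marking or a paid step, and the paid steps have total weight $\eps-\eps'<\eps$.
\end{proof}

All our forcings are ccc. So they preserve stationary subsets of $\omega_{1}$, and every club of an extension contains a club of the ground model. First we show that old hitting systems survive.

\begin{proposition}\label{preserve}
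If $\U$ respects a hitting system $(\I,\langle Y_{\alpha}:\alpha\in S\rangle)$, then this system is hitting in the extension by $\LL(\U,f)$.
\end{proposition}
\begin{proof}
Let $\dot{B}$ be a name for a subset of $\omega^{r}$. Let $B^{*}\subseteq\Sigma_{0}\times\omega^{r}$ consist of the pairs $((t,\eps,\emptyset),u)$ such that some condition with stem $t$ forces $u\in\dot{B}$. Almost all $\alpha\in S$ satisfy the conclusion of Lemma \ref{closure} for $B^{*}$. Fix such an $\alpha$, and let $p=(s,\tau,\eps)$ force that $\dot{B}$ is large. It suffices to find an extension of $p$ forcing that $\dot{B}$ meets $(Y_{\alpha})^{r}$.

Let $Z\in\I$ and suppose that $(s,\eps,\emptyset)\notin\overline{B^{*}[\omega\setminus Z]}$. Lemma \ref{translation}(a), applied to the complement of this closure, gives a guide $\tau'$ such that no extension of $(s,\tau',\eps)$ forces any $u\in(\omega\setminus Z)^{r}$ into $\dot{B}$. This is impossible, because $(s,\tau',\eps)$ is compatible with $p$.

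So $(s,\eps,\emptyset)$ belongs to $\overline{B^{*}[\omega\setminus Z]}$ for all $Z\in\I$, and hence to $\overline{B^{*}[Y_{\alpha}]}$. By Lemma \ref{translation}(b), used in $\Sigma_{0}$ with $Y=\omega$, the condition $p$ allows the stem of a condition $q$ which forces some $u\in(Y_{\alpha})^{r}$ into $\dot{B}$. By \eqref{compatible}, $p$ and $q$ have a common extension.
\end{proof}

Next we show that the forcing creates a new hitting system. This is the reason for allowing errors: finitely many values of $\ell$ can be taken from a set outside $\U$ at an arbitrarily small cost.

\begin{proposition}\label{create}
Let $S\subseteq\omega_{1}$ be stationary and let $Y_{\alpha}\subseteq\omega$ for $\alpha\in S$. Suppose that each member of $\U$ meets $Y_{\alpha}$ for all but countably many $\alpha\in S$. Then $(\I^{\ell},\langle Y_{\alpha}:\alpha\in S\rangle)$ is a hitting system in the extension by $\LL(\U,f)$.
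\end{proposition}
\begin{proof}
Let $\dot{B}$ be a name for a subset of $\omega^{r}$. Let $O$ be the set of all $(t,\eps,H)\in\Sigma_{r}$ such that, for some $u\in(t[H])^{r}$, some condition with stem $t$ forces $u\in\dot{B}$. For all but countably many $\alpha\in S$ the set $Y_{\alpha}$ meets every member of $\U_{O}$. Fix such an $\alpha$, and let $p=(s,\tau,\eps)$ force that $\dot{B}$ is large with respect to $\I^{\ell}$. Again, we look for an extension of $p$ forcing that $\dot{B}$ meets $(Y_{\alpha})^{r}$. Since $f$ tends to $0$, after lengthening the stem without errors we may assume that $r\cdot f(j)\leq\eps/2$ for all $j\geq|s|$.

We claim that $(s,\eps/2,\emptyset)\in\overline{O}$. Otherwise let $\tau'$ be the guide given by Lemma \ref{translation}(a) for this point and $G=\Sigma_{r}\setminus\overline{O}$. Consider a generic filter containing both $p$ and $p'=(s,\tau',\eps/2)$. Let $N$ be the set of all $j\geq|s|$ which are not $\tau'$-errors of $\ell$. Then
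\[
\ell^{-1}[\omega\setminus\ell[N]]\subseteq\omega\setminus N\in\I_{f},
\]
so $\omega\setminus\ell[N]\in\I^{\ell}$. By largeness, the value of $\dot{B}$ contains some $u\in(\ell[N])^{r}$. Choose $H\subseteq N$ with $|H|\leq r$ and $u\in(\ell[H])^{r}$. In the generic filter take a condition below $p'$ which forces $u\in\dot{B}$ and whose stem $t$ satisfies $H\subseteq|t|$. Then the point $(t,\eps/2-\err_{\tau'}(s,t),H)$ belongs to $O$. By the choice of $\tau'$ it also belongs to $G$. This contradiction proves the claim.

By Lemma \ref{translation}(b) there is $(t,\eps',H)\in O$ with $s\subseteq t$, $H\subseteq[|s|,|t|)$, $t[H]\subseteq Y_{\alpha}$ and
\[
\err_{\tau}(s,t)<\eps/2+\sum_{j\in H}f(j)\leq\eps.
\]
So $p$ allows $t$, and some condition with stem $t$ forces an element of $(Y_{\alpha})^{r}$ into $\dot{B}$. We conclude by \eqref{compatible}.
\end{proof}

Limit stages are handled by the usual argument for $\omega$-hitting families (see \cite{Dow} and \cite{BrendleHrusak}).

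\begin{lemma}\label{limit}
Let $\langle\PP_{\gamma}:\gamma\leq\eta\rangle$ be a finite support iteration of ccc forcings, where $\eta$ is a limit ordinal. If a system $(\I,\langle Y_{\alpha}:\alpha\in S\rangle)$ is forced to be hitting by each $\PP_{\gamma}$ with $\gamma<\eta$, then it is forced to be hitting by $\PP_{\eta}$.
\end{lemma}
\begin{proof}
A set which is large in some model is large in every smaller model containing it and the system. This settles the case of uncountable cofinality, in which no reals appear at stage $\eta$.

Let $\langle\gamma_{n}:n\in\omega\rangle$ be cofinal in $\eta$, and let $\dot{B}$ be a $\PP_{\eta}$-name for a subset of $\omega^{r}$. Let $\dot{B}_{n}$ be a $\PP_{\gamma_{n}}$-name for the set of all $u$ such that $q\Vdash u\in\dot{B}$ for some $q\in\PP_{\eta}$ with $q|_{\gamma_{n}}$ in the generic filter. Then $\dot{B}\subseteq\dot{B}_{n}$ is forced. By ccc, for almost all $\alpha\in S$ and for every $n$, the forcing $\PP_{\gamma_{n}}$ forces that if $\dot{B}_{n}$ is large, then it meets $(Y_{\alpha})^{r}$.

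Fix such an $\alpha$ and let $p$ force that $\dot{B}$ is large. Choose $n$ with $p\in\PP_{\gamma_{n}}$. Then $p$ forces in $\PP_{\gamma_{n}}$ that $\dot{B}_{n}$ is large. So there are $u\in(Y_{\alpha})^{r}$, a condition $q\Vdash u\in\dot{B}$, and $p'\in\PP_{\gamma_{n}}$ below both $p$ and $q|_{\gamma_{n}}$. The condition $p'\cup q|_{[\gamma_{n},\eta)}$ extends $p$ and forces $u\in\dot{B}$.
\end{proof}

We now have all the tools needed for the main result.

\begin{theorem}\label{main}
If ZFC is consistent, then it is consistent that $\add(\Meager)=\continuum=\omega_{2}$ and $\I(\A)\leq_{K}\J$ for every m.a.d. family $\A$ and every tall analytic $P$-ideal $\J$.
\end{theorem}
\begin{proof}
Let the ground model satisfy GCH, $\diamondsuit$ and $\diamondsuit(\{\delta<\omega_{2}:\mathrm{cf}(\delta)=\omega_{1}\})$. For example, we may start from $L$. For each $X\subseteq\omega_{1}$, the set of places where the $\diamondsuit$-sequence guesses $X$ is stationary, and for different $X$ these sets have countable intersections. So we can fix stationary sets $S_{\delta}\subseteq\omega_{1}$, $\delta<\omega_{2}$, with pairwise countable intersections. Fix also a bijection $h:\omega_{2}\rightarrow H(\omega_{2})$ and sets $D_{\delta}\subseteq h[\delta]$ such that each $X\subseteq H(\omega_{2})$ satisfies $X\cap h[\delta]=D_{\delta}$ for stationarily many $\delta$ of cofinality $\omega_{1}$.\\

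\emph{Construction of the iteration.} We define a finite support iteration $\langle\PP_{\delta}:\delta\leq\omega_{2}\rangle$ of ccc forcings of size at most $\omega_{1}$, represented so that $\PP_{\omega_{2}}\subseteq H(\omega_{2})$. Denote the extension by $\PP_{\delta}$ by $M_{\delta}$. Then CH holds in $M_{\delta}$ for $\delta<\omega_{2}$.

Working in $M_{\delta}$, call $\delta$ \emph{active} if $D_{\delta}$ is a $\PP_{\delta}$-name whose value has the form $\A_{\delta}\cup\{f_{\delta}\}$, where $\A_{\delta}$ is a m.a.d. family in $M_{\delta}$ and $f_{\delta}$ is a weight. Each active $\delta$ will produce a system $\mathcal{S}_{\delta}=(\I_{\delta},\langle Y^{\delta}_{\alpha}:\alpha\in S_{\delta}\rangle)$ in $M_{\delta+1}$. We maintain the following inductive hypothesis for $\gamma\leq\omega_{2}$:
\begin{center}
$(*)_{\gamma}$\quad for every active $\delta<\gamma$, the system $\mathcal{S}_{\delta}$ is hitting in $M_{\gamma}$.
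\end{center}

If $\delta$ is not active, we use the trivial forcing. If $\delta$ is active, apply Proposition \ref{ultrafilter} in $M_{\delta}$ to $\A_{\delta}$ and to the at most $\omega_{1}$ earlier systems. We obtain a sequence $\langle T_{\alpha}:\alpha<\omega_{1}\rangle$ generating an ultrafilter $\U_{\delta}$ which is disjoint from $\I(\A_{\delta})$ and respects the earlier systems. By maximality of $\A_{\delta}$, for each $\alpha\in S_{\delta}$ we can choose an infinite $Y^{\delta}_{\alpha}\subseteq T_{\alpha}$ contained in a member of $\A_{\delta}$. Each member of $\U_{\delta}$ almost contains all but countably many of the sets $Y^{\delta}_{\alpha}$. We force with $\LL(\U_{\delta},f_{\delta})$, call the generic function $\ell_{\delta}$, and put
\[
\I_{\delta}=\{Z\subseteq\omega:\ell_{\delta}^{-1}[Z]\in\I_{f_{\delta}}\}.
\]
Propositions \ref{preserve} and \ref{create} give $(*)_{\delta+1}$. For a limit $\gamma$, we get $(*)_{\gamma}$ from Lemma \ref{limit}, applied in $M_{\delta+1}$ to the remaining part of the iteration.\\

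\emph{The final model.} Let $\A$ be a m.a.d. family and let $f$ be a weight in $M_{\omega_{2}}$. We first check that there are unboundedly many active $\delta$ with $\A_{\delta}\subseteq\A$ and $f_{\delta}=f$. Take names $\dot{\A}$ and $\dot{f}$ which are forced by the trivial condition $\mathbf{1}$ to be a m.a.d. family and a weight. Let $X$ be the set of all pairs $(\dot{x},p)$ such that $\dot{x}$ is a nice name for a set of hereditarily finite sets and $p\Vdash\dot{x}\in\dot{\A}\cup\{\dot{f}\}$. Each $\PP_{\gamma}$ with $\gamma<\omega_{2}$ has at most $\omega_{1}$ such nice names, and each nice name is countable. So for all $\delta$ of cofinality $\omega_{1}$ in some club, $X\cap h[\delta]$ is a $\PP_{\delta}$-name which contains, paired with $\mathbf{1}$:
\begin{itemize}
\item[--] a name for $\dot{f}$ and names for infinitely many distinct members of $\dot{\A}$,
\item[--] for each nice $\PP_{\delta}$-name $\dot{y}$ for an infinite subset of $\omega$, a name for a member of $\dot{\A}$ having infinite intersection with $\dot{y}$.
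\end{itemize}
Every such $\delta$ with $D_{\delta}=X\cap h[\delta]$ is as required.

Fix one of these $\delta$. We claim that $\A\subseteq\I_{\delta}$. If $A\in\A_{\delta}$, then $A\notin\U_{\delta}$, so $A\in\I_{\delta}$ by Lemma \ref{generic}. If $A\in\A\setminus\A_{\delta}$, then $A$ is almost disjoint from all members of $\A_{\delta}$, and hence from all the sets $Y^{\delta}_{\alpha}$. Since $\mathcal{S}_{\delta}$ is hitting in $M_{\omega_{2}}$, Lemma \ref{basic}(a) gives $A\in\I_{\delta}$. Thus $\ell_{\delta}$ witnesses $\I(\A)\leq_{K}\I_{f}$. As $f$ was arbitrary, Lemma \ref{weight} shows that $\I(\A)$ is Kat\v{e}tov below every tall analytic $P$-ideal.

Counting names gives $\continuum\leq\omega_{2}$. Dominating reals are added at unboundedly many stages by Lemma \ref{generic}, and so are Cohen reals, since the supports are finite. Hence $\add(\Meager)=\min\{\bbb,\cov(\Meager)\}=\omega_{2}$.
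\end{proof}

\begin{corollary}\label{consequences}
It is consistent that both of the following hold:
\begin{itemize}
\item[--] every m.a.d. family is contained in a summable ideal, so there are no Laflamme families,
\item[--] every m.a.d. family is destroyed by adding one random real.
\end{itemize}
\end{corollary}
\begin{proof}
Work in the model of Theorem \ref{main}, and let $\ell$ witness $\I(\A)\leq_{K}\SUM$. Then $\A\subseteq\I_{g}$, where $g(k)=\sum\{\frac{1}{j+1}:\ell(j)=k\}$.

Random forcing adds a set $R\subseteq\omega$ which is generic for the product measure in which $j\in R$ has probability $\frac{1}{j+1}$. By the Borel--Cantelli lemmas, $R$ is infinite and is almost disjoint from all ground model members of $\SUM$. These include the fibers of $\ell$ and the sets $\ell^{-1}[A]$ for $A\in\A$. So $\ell[R]$ is infinite and almost disjoint from every member of $\A$.
\end{proof}

The model does contain Cohen-indestructible m.a.d. families, since these exist under $\bbb=\continuum$ (see \cite{Hrusak}). Also, in this model the restriction to $P$-ideals cannot be dropped, even for $F_{\sigma}$-ideals. Recall that $\ED_{fin}$ is the tall $F_{\sigma}$-ideal of those subsets of $\Delta=\{(n,i):i\leq n\}$ whose vertical sections have bounded size.

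\begin{proposition}
If $\bbb=\continuum$, then there is a m.a.d. family $\A$ with $\I(\A)\not\leq_{K}\ED_{fin}$.
\end{proposition}
\begin{proof}
Start with an infinite partition of $\omega$ into infinite sets, treat all maps $\pi:\Delta\rightarrow\omega$ in a recursion of length $\continuum$, and extend the resulting family to a maximal one. At a given step we have an almost disjoint family $\A$ of size less than $\bbb$ and a map $\pi$. We may assume that $\pi$ witnesses $\I(\A)\leq_{K}\ED_{fin}$. It suffices to find $X$, almost disjoint from all members of $\A$, with $\pi^{-1}[X]\notin\ED_{fin}$.

By recursion on $k\geq1$ we choose finite families $\mathcal{F}_{k}\subseteq\A$ and sets $s_{k,m}\subseteq\Delta$, $m\in\omega$. By the assumption on $\pi$, we can take for $s_{k,m}$ a $k$-element subset of one column such that $\pi[s_{k,m}]$ is disjoint from $m$ and from all members of $\bigcup_{j<k}\mathcal{F}_{j}$. Passing to a subsequence $k$ times, we arrange that for each $i<k$ the images of the $i$-th elements of the sets $s_{k,m}$ form a set which is either contained in a member of $\A$ or almost disjoint from all of them. Let $\mathcal{F}_{k}$ collect the members of $\A$ used here.

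Each $A\in\A$ has finite intersection with $X_{k}=\bigcup_{m}\pi[s_{k,m}]$ for all but at most one $k$. As $|\A|<\bbb$, there is $d\in\omega^{\omega}$ such that each $A\in\A$ satisfies $A\cap X_{k}\subseteq d(k)$ for all but finitely many $k$. Then $X=\bigcup_{k}\pi[s_{k,d(k)}]$ is as required.
\end{proof}

\begin{question}
Is it consistent that $\I(\A)\leq_{K}\ED_{fin}$ for every m.a.d. family $\A$?
\end{question}

\section{Antichain numbers of $\mathcal{P}(\omega)/\J$ and the number $\aaa$}

A \emph{$\J$-antichain} is a subfamily of $\J^{+}$ whose pairwise intersections lie in $\J$. As in \cite{Cieslak}, $\aaa(\J)$ denotes the least size of an uncountable maximal $\J$-antichain. Stepr\=ans, Brendle and Cie\'slak found Borel ideals for which $\aaa(\J)<\bbb\leq\aaa$ is consistent (see \cite{Cieslak}). As for upper bounds, we have the following.

\begin{theorem}(Farkas and Soukup, \cite{FarkasSoukup})
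$\aaa(\Z)\leq\aaa$.
\end{theorem}

This is proved by lifting. Let $I_{n}=[2^{n},2^{n+1})$, and for a m.a.d. family $\A$ put $\widehat{\A}=\{\bigcup_{n\in A}I_{n}:A\in\A\}$. Then $\widehat{\A}$ is a maximal $\Z$-antichain. It is also a $\SUM$-antichain, but here maximality may fail for all $\A$ at once.

\begin{proposition}
$\widehat{\A}$ is a maximal $\SUM$-antichain if and only if $\A$ is not contained in any summable ideal. In particular, it is consistent that $\widehat{\A}$ is not a maximal $\SUM$-antichain for any m.a.d. family $\A$.
\end{proposition}
\begin{proof}
For $C\subseteq\omega$ let $g_{C}(n)=\sum\{\frac{1}{k+1}:k\in C\cap I_{n}\}$. The set $C$ witnesses that $\widehat{\A}$ is not maximal exactly when $g_{C}$ has divergent sum and $\A\subseteq\I_{g_{C}}$. Every summable ideal $\I_{g}$ is of the form $\I_{g_{C}}$, because we can choose $C$ with $|g_{C}(n)-\min\{g(n),\frac{1}{2}\}|\leq2^{-n}$ for all $n$. The last statement follows from Corollary \ref{consequences}.
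\end{proof}

We will now show that $\aaa(\J)\leq\aaa$ is not provable for Borel ideals in general. I am not aware of an earlier example of this kind. Fix a countable dense set $\Omega\subseteq\Cantor$ and a bijection $q\mapsto n_{q}$ from $\Omega$ onto $\omega$. For $p,q\in\Omega$ let $O^{p}_{q}$ be the set of all $x\in\Cantor$ whose first difference from $p$ is at $n_{q}$. For a fixed $p$ these clopen sets partition $\Cantor\setminus\{p\}$, and every neighbourhood of $p$ contains all but finitely many of them.

\begin{definition}
For $A\subseteq\Omega$ and $p\in\Omega$ let $d_{p}A=\{q\in\Omega:A\cap O^{p}_{q}\text{ is infinite}\}$. For $\sigma=\langle p_{1},\dots,p_{k}\rangle\in\Omega^{<\omega}$ let $d_{\sigma}A=d_{p_{k}}\cdots d_{p_{1}}A$, where $d_{\emptyset}A=A$. Define
\[
\mathcal{D}=\{A\subseteq\Omega:d_{\sigma}A\text{ is nowhere dense for every }\sigma\in\Omega^{<\omega}\}.
\]
\end{definition}

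Each $d_{p}$ is a Borel map which preserves finite unions and sends finite sets to $\emptyset$. Hence $\mathcal{D}$ is a Borel ideal. The next proof extends the familiar argument that fewer than $\cov(\Meager)$ nowhere dense sets do not generate a tall ideal (see \cite{BHH}).

\begin{theorem}\label{borel}
$\cov(\Meager)\leq\aaa(\mathcal{D})$.
\end{theorem}
\begin{proof}
Let $\mathcal{B}$ be an uncountable $\mathcal{D}$-antichain of size less than $\cov(\Meager)$. There are $\sigma=\langle p_{1},\dots,p_{k}\rangle$ and a nonempty clopen set $O$ such that $d_{\sigma}B$ is dense in $O$ for infinitely many $B\in\mathcal{B}$. Pick $p=p_{k+1}\in\Omega\cap O$ and put $\rho=\sigma^{\frown}p$. The set $X_{k+1}=\{q:O^{p}_{q}\subseteq O\}$ is cofinite in $\Omega$. Label its elements $q$ by distinct sets $B(q)\in\mathcal{B}$ such that $d_{\sigma}B(q)$ is dense in $O$.

Fix $q\in X_{k+1}$. The sets $d_{\sigma}(B\cap B(q))$, for $B\in\mathcal{B}\setminus\{B(q)\}$, are nowhere dense. Since $|\mathcal{B}|<\cov(\Meager)$, some point of $O^{p}_{q}$ lies outside all their closures. Let $b_{q}\subseteq O^{p}_{q}\cap d_{\sigma}B(q)$ be an infinite set converging to this point. Then
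\begin{equation}\label{finite}
b_{q}\cap d_{\sigma}(B\cap B(q))\text{ is finite for every }B\in\mathcal{B}\setminus\{B(q)\}.
\end{equation}
Let $X_{k}=\bigcup_{q}b_{q}$, and label each $z\in b_{q}$ by $B(z)=B(q)$.

We continue downwards, keeping $z\in d_{\rho|_{i}}B(z)$ for all $z\in X_{i}$. Each level $i$ has its own labelling. Given $X_{i}$ with $1\leq i\leq k$, choose for every $z\in X_{i}$ an infinite convergent subset of $O^{p_{i}}_{z}\cap d_{\rho|_{i-1}}B(z)$ and label its elements by $B(z)$. Let $X_{i-1}$ be the union of the chosen sets. Finally, put $X=X_{0}$. Then $d_{\rho|_{i}}X=X_{i}$ for all $i\leq k+1$. In particular $d_{\rho}X$ is dense, so $X\in\mathcal{D}^{+}$. It remains to show that $d_{\nu}(X\cap B)$ is nowhere dense for all $B\in\mathcal{B}$ and $\nu\in\Omega^{<\omega}$.

Suppose first that $\nu$ does not extend $\rho$. For $i\leq k$ the set $X_{i}$ has at most one accumulation point in each $O^{p_{i+1}}_{z}$. So its closure is countable, and $X_{i}$ is nowhere dense. Moreover, each $p'\in\Omega\setminus\{p_{i+1}\}$ has a neighbourhood with at most one accumulation point of $X_{i}$, and therefore $d_{p'}X_{i}$ is finite. Hence $d_{\nu}X$ is either finite or equal to some $X_{i}$ with $i\leq k$. In both cases it is nowhere dense.

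Suppose now that $\nu$ extends $\rho$. We check by induction on $i\leq k$ that every $z\in d_{\rho|_{i}}(X\cap B)$ belongs to $d_{\rho|_{i}}(B\cap B(z))$. For $i=0$ this holds because $z\in B(z)$. For $i>0$, the set $O^{p_{i}}_{z}\cap d_{\rho|_{i-1}}(X\cap B)$ is infinite. Its elements lie in $X_{i-1}$ and have the label $B(z)$, so by induction they belong to $d_{\rho|_{i-1}}(B\cap B(z))$. This gives the inductive step. Taking $i=k$, we obtain
\[
O^{p}_{q}\cap d_{\sigma}(X\cap B)\subseteq b_{q}\cap d_{\sigma}(B\cap B(q))\quad\text{for }q\in X_{k+1}.
\]
By \eqref{finite}, the set $d_{\rho}(X\cap B)$ has at most one element. So $d_{\nu}(X\cap B)$ is finite. We conclude that $\mathcal{B}$ is not maximal.
\end{proof}

In Cohen's model $\aaa=\omega_{1}<\cov(\Meager)=\continuum$ (see \cite{Blass}). This gives the following.

\begin{corollary}
$\aaa<\aaa(\mathcal{D})=\continuum$ holds in Cohen's model.
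\end{corollary}

Two problems are left open by these results. The first asks whether the failure of lifting for the summable ideal can affect its antichain number (compare \cite{FarkasSoukup}).

\begin{question}
Is $\aaa<\aaa(\SUM)$ consistent?
\end{question}

The second is motivated by the recent theorem of Pelayo G\'omez \cite{Pelayo} that $\ddd=\omega_{1}$ implies $\aaa=\omega_{1}$.

\begin{question}
Does $\ddd=\omega_{1}$ imply $\aaa(\J)=\omega_{1}$ for every Borel ideal $\J$?
\end{question}

\end{document}
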